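\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Lo}{\otimes^{\mathsf L}}
\newcommand{\RG}{\mathsf{R}\Gamma}
\newcommand{\RHom}{\mathsf{R}\mathrm{Hom}}
\newcommand{\Rlim}{\mathsf{R}\!\lim}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator*{\colim}{colim}

\title{The Fourier transform and Cartier biduality for flat commutative group schemes}
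\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\small\textsc{Abstract.} Let $G$ be any flat, separated, commutative group scheme of finite type over a noetherian base. We prove that the Fourier transform from $G$ to its Cartier dual $\underline{\Hom}(G,\mathsf B\Gm)$ is an equivalence of derived categories, and that $G$ is its own double dual on noetherian schemes. The fibres of $G$ may degenerate arbitrarily, and the dual need not be algebraic. In characteristic zero we deduce a Fourier equivalence for relative $\mathcal D$-modules.
\end{abstract}

\section{Introduction}

Let $G$ be a commutative group scheme over a base $S$. A \emph{character} of $G$ over an $S$-scheme $T$ is a commutative extension of $G_T$ by $\Gm$, or equivalently a multiplicative line bundle on $G_T$. Characters form a commutative group stack
\[G^\vee=\underline{\Hom}(G,\mathsf B\Gm),\]
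the Cartier dual of $G$. Twisting a complex by a character and taking cohomology defines the \emph{Fourier transform}
\[\Phi\colon \D_{\mathrm{qc}}(G)\to\D_{\mathrm{qc}}(G^\vee).\]
The analogy with Pontryagin duality raises two basic questions. Is $\Phi$ an equivalence? Is $G$ the dual of $G^\vee$?

For abelian schemes, tori and finite flat groups, one answers both by first computing $G^\vee$. Two things obstruct this method in general. Ribeiro and Rosengarten \cite[Thm.~C]{RR} show that, over $\mathbb Q$, the sheaf $\underline{\operatorname{Ext}}^1(\Ga,\Gm)$ has nonzero sections on every reduced affine scheme that is not seminormal. So even $\Ga^\vee$ is larger than the expected stack $\mathsf B\widehat{\mathbb G}_a$. The second obstruction is degeneration. If $G$ is the identity component of the N\'eron model of a Tate curve, then $G^\vee$ is an elliptic curve over the generic point and is $\mathsf B\mathbb Z$ over every thickening of the closed point. No algebraic stack behaves in this way.

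We show that both questions nevertheless have a positive answer. Throughout, a \emph{flat group} means a flat, separated, commutative group scheme of finite type.

\subsection*{The Fourier transform}

The category $\D_{\mathrm{qc}}(G^\vee)$ is defined as for any stack: it is the limit of the derived $\infty$-categories of all ordinary affine schemes mapping to $G^\vee$.

\begin{introthm}[\ref{main}]\label{A}
Let $G$ be a flat group over a locally noetherian scheme $S$. Then the Fourier transform
\[\Phi\colon \D_{\mathrm{qc}}(G)\to\D_{\mathrm{qc}}(G^\vee)\]
is an equivalence. It takes convolution to tensor product.
\end{introthm}

The theorem applies to semiabelian schemes, N\'eron models of abelian varieties, and generalized Jacobians of families of curves, over bases that may be singular, nonreduced or of mixed characteristic. It also applies to all commutative algebraic groups over any field, smooth or not. For $\Ga$ over $\mathbb Q$, it shows that quasi-coherent sheaves do not detect the extra sections found in \cite{RR}: by \cite[Ex.~2.2.12]{Bha22}, the restriction $\D_{\mathrm{qc}}(\Ga^\vee)\to\D_{\mathrm{qc}}(\mathsf B\widehat{\mathbb G}_a)$ is then an equivalence.

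The model for Theorem~\ref{A} is Mukai's theorem for abelian varieties \cite{Muk}, which we use. Laumon extended it to generalized 1-motives over a field of characteristic zero \cite{Lau}. Versions for groups and stacks assembled from abelian schemes, tori, lattices and finite groups appear in \cite{Pol} and \cite[App.~A]{CZ}. Recently, Dhillon and Nasserden treated proper flat groups over a discrete valuation ring \cite{DN}. Arinkin and Mundinger treated affine groups with Mittag-Leffler coordinate ring, over a noetherian ring with a dualizing complex, taking as dual the classifying stack of $\underline{\Hom}(G,\Gm)$ \cite{AM}. See \cite{BK,RC} for such transforms in spectral and analytic geometry.

For degenerating abelian varieties, the closest earlier result is due to Arinkin and Fedorov \cite{AF}. In characteristic zero, for a class of degenerations with a compactification over a smooth base, they construct a fully faithful partial transform relating the compactification and its Picard space. To our knowledge, Theorem~\ref{A} is new already for a semiabelian scheme with bad reduction over a discrete valuation ring.

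\subsection*{Biduality}

Evaluation of characters gives a homomorphism $G\to G^{\vee\vee}$. Brochard proved that it is invertible for many group stacks of locally constant type \cite{Bro}, and Dhillon and Nasserden proved this for all proper flat group algebraic spaces of finite presentation \cite{DN}. We need neither constancy nor properness.

\begin{introthm}[\ref{bidual}, \ref{ff}]\label{B}
Let $G$ be a flat group over a locally noetherian scheme $S$. For every locally noetherian $S$-scheme $T$, the map
\[G(T)\to G^{\vee\vee}(T)\]
is an equivalence. Consequently, $G\mapsto G^\vee$ is a fully faithful contravariant functor from flat groups to commutative group stacks.
\end{introthm}

Unlike \cite{Bro,DN}, we make no claim about non-noetherian $T$.

\subsection*{$\mathcal D$-modules}

In characteristic zero, the Cartier dual of the de Rham space $G_{\dR}=G/\widehat G$ parametrizes multiplicative line bundles with connection. Over a field it is studied in \cite{Rib}, and it fails to be representable when $G$ has a unipotent part. The next result extends the transform of Laumon and Rothstein \cite{Lau,Rot} to arbitrary families.

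\begin{introthm}[\ref{derham}]\label{C}
Let $G$ be a flat group over a locally noetherian $\mathbb Q$-scheme $S$. Then twisted de Rham cohomology defines an equivalence
\[\D_{\mathrm{qc}}(\mathcal D_{G/S})\simeq\D_{\mathrm{qc}}(G_{\dR}^\vee).\]
\end{introthm}

\subsection*{Outline of the main arguments}

We never compute $G^\vee$. Let $\Psi$ be the right adjoint of $\Phi$. It is easy to see that $\Phi$ is conservative, so the problem is to show that the counit $\Phi\Psi\to\mathrm{id}$ is invertible.

In Section~\ref{sec:origin} we prove that the counit is invertible along every section $S\to G^\vee$. We cover $G^\vee$ by an ind-affine scheme of framed characters, which is formally smooth over it. The group $\rH^0(G,L)$ is dual to the ring of functions on the space of trivializations of the character $L$. The higher cohomology of $L$ can be killed by deforming $L$, and formal smoothness lifts these deformations to the cover.

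This does not yet reach all characters, because $\Psi$ is not known to commute with base change. It does commute with \emph{proper flat} base change. In Section~\ref{sec:families} we therefore construct a proper family of characters containing all characters over a nonempty open subset of the base. For smooth groups with connected fibres, characters extend after blowing up. The reduced fibre theorem reduces the general case to this one, up to multiplication by an integer.

Section~\ref{sec:main} combines these results by noetherian induction and descent for blow-ups. Sections~\ref{sec:bidual} and~\ref{sec:dR} deduce Theorems~\ref{B} and~\ref{C}.

\section{Characters and the Fourier transform}

We write $\D$ for $\D_{\mathrm{qc}}$, and functors between derived categories are derived. A geometric point is a map from the spectrum of an algebraically closed field. We often use that a complex on a noetherian scheme is zero if its fibres at all geometric points are zero \cite[Lem.~2.12]{Nee}.

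Let $q\colon G\to S$ be a flat group over a locally noetherian scheme, with group law $m$ and zero section $e$. A character $\chi\in G^\vee(T)$ is a line bundle $L_\chi$ on $G_T$ with an associative and commutative isomorphism $\mu\colon m^*L_\chi\to L_\chi\boxtimes L_\chi$. This trivializes $e^*L_\chi$. We denote the trivial character by $\mathbf 1\colon S\to G^\vee$.

The functor $G^\vee$ commutes with filtered colimits of rings. When $S$ is affine, it is thus the colimit of the affine $S$-schemes of finite type mapping to it, which we call \emph{test schemes}. For every $S$-scheme $Y$ we then have
\begin{equation}\label{limit}
\D(G^\vee_Y)=\lim_{T\to G^\vee}\D(T\times_SY),
\end{equation}
with $T$ running over test schemes. In particular, an object of $\D(G^\vee)$ is zero if it vanishes at all geometric points.

The Fourier transform is defined by
\[\chi^*\Phi(M)=q_{T,*}(M_T\otimes L_\chi),\qquad \chi\in G^\vee(T).\]
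This is compatible with pullback in $T$ because $q$ is flat. We write $\Phi_Y$ for the transform of $G_Y$. The functor $\Phi$ is linear over $\D(S)$ and preserves colimits, so it has a right adjoint $\Psi$. Set $M*M'=m_*(M\boxtimes M')$. The K\"unneth and projection formulas give
\begin{equation}\label{formulas}
\Phi(M*M')\simeq\Phi M\otimes\Phi M',\qquad \Phi(M\otimes L_\chi)\simeq t_\chi^*\Phi M,\qquad \Phi f_*\simeq (f^\vee)^*\Phi.
\end{equation}
Here $t_\chi$ is translation by $\chi\in G^\vee(S)$, and $f$ is a homomorphism of flat groups.

We need the structure of $G$ only over artinian rings.

\begin{lemma}\label{artin}
Let $G$ be a flat group over an artinian local ring $(\Lambda,\mathfrak m)$ with algebraically closed residue field $\kappa$. There is an affine, faithfully flat homomorphism $f\colon G\to A$ to an abelian scheme.
\end{lemma}

\begin{proof}
Some $n\geq1$ kills the finite group $G_\kappa/(G^0_\kappa)_\red$. Composing $[n]$ with the Chevalley quotient $(G^0_\kappa)_\red\to A_\kappa$ gives a surjection $f_\kappa\colon G_\kappa\to A_\kappa$ with affine kernel. It suffices to lift a nonzero multiple of $f_\kappa$. Indeed, the lift is flat by the fibre criterion, and affineness is insensitive to nilpotents.

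Suppose that $\kappa$ has characteristic $p>0$. Lift $A_\kappa$ to an abelian scheme $A$ \cite[Thm.~2.2.1]{Oor}. We use Drinfeld's argument \cite[Lem.~1.1.3]{Kat}. For every $\Lambda$-algebra $R$, the map $A(R)\to A(R/\mathfrak mR)$ is onto, and its kernel is killed by a power $p^r$ independent of $R$. Lifting and multiplying by $p^r$ defines a homomorphism $A(R/\mathfrak mR)\to A(R)$. Precomposing with $G(R)\to G(R/\mathfrak mR)\to A(R/\mathfrak mR)$ gives a lift of $p^rf_\kappa$.

In characteristic zero, $G$ is smooth. The affine part $H_\kappa$ of $G^0_\kappa$ is a product of copies of $\Ga$ and $\Gm$. Let $H$ be the same product over $\Lambda$. The successive obstructions to lifting $H_\kappa\to G_\kappa^0$ are symmetric $2$-cocycles on $H_\kappa$ with values in vector groups. They are coboundaries, as commutative extensions of $H_\kappa$ by $\Ga$ split. The lift $H\to G^0$ is a closed immersion, and $A=G^0/H$ is an abelian scheme by \cite[Exp.~VI$_\mathrm A$, 3.2]{SGA3}. Take for $f$ the composition of $[n]\colon G\to G^0$ with the quotient map.
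\end{proof}

\begin{lemma}\label{field}
Let $f\colon G\to A$ be an affine, faithfully flat homomorphism from a flat group to an abelian variety, over an algebraically closed field $\kappa$. Let $L$ be a character of $G$ over $\kappa$. Then $L$ is the pullback of a character of $A$, and $f_*L$ is a filtered union of iterated extensions of line bundles in $\operatorname{Pic}^0(A)$.
\end{lemma}

\begin{proof}
Put $H=\ker f$. An extension of $H$ by $\Gm$ is a commutative affine group, hence the product of a diagonalizable group and a unipotent group. The identity of $\Gm$ extends to a homomorphism on the diagonalizable factor, so the extension splits. Thus $\operatorname{Ext}^1(A,\Gm)\to\operatorname{Ext}^1(G,\Gm)$ is onto.

By the projection formula, we may now take $L=\cO_G$. The sheaf $f_*\cO_G$ is associated with the $H$-torsor $f$ and the regular representation of $H$. This representation is a filtered union of iterated extensions of homomorphisms $H\to\Gm$. The line bundle associated with such a homomorphism is a character of $A$, so it lies in $\operatorname{Pic}^0(A)$.
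\end{proof}

\begin{corollary}\label{conservative}
The functor $\Phi$ is conservative.
\end{corollary}

\begin{proof}
Suppose that $\Phi M=0$. Let $s$ be a geometric point of $S$, and choose $f\colon G_s\to A$ as in Lemma~\ref{artin}. The Fourier--Mukai transform of $f_*M_s$ is a pullback of $\Phi M$, so it is zero. By Mukai's theorem $f_*M_s=0$, and so $M_s=0$ because $f$ is affine. Hence $M=0$.
\end{proof}

Let $Z$ be a closed subscheme of a noetherian scheme $T$, with infinitesimal neighbourhoods $Z_n$. Put $\D(\widehat T)=\lim_n\D(Z_n)$, and let $\D_Z(T)$ consist of the complexes that vanish on $T\setminus Z$. Restriction gives an equivalence
\begin{equation}\label{completion}
\D_Z(T)\simeq\D(\widehat T),
\end{equation}
and $\Rlim$ identifies $\D(\widehat T)$ with the derived complete objects of $\D(T)$. See \cite[\S\S2.1--2.2]{HLP} or \cite[Props.~6.8.2 and 7.1.3]{GR}. The following is a form of pro-cdh descent; compare \cite{KST}.

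\begin{lemma}\label{blowup}
Let $b\colon T'\to T$ be proper and an isomorphism over $T\setminus Z$. Let $\widehat T'$ be the completion along $b^{-1}(Z)$. Then $\D(T)\to\D(T')\times_{\D(\widehat T')}\D(\widehat T)$ is an equivalence.
\end{lemma}

\begin{proof}
Regard objects over the completions as derived complete complexes. The right adjoint sends a compatible pair $(M',N)$ to $b_*M'\times_{(b_*M')^\wedge}N$.

The cone of $\cO_T\to b_*\cO_{T'}$ is bounded and coherent, with support in $Z$. Its tensor product with any $M$ is therefore complete. So $M\to b_*b^*M$ and its completion have the same cone, which says that the unit is invertible.

It remains to see that the right adjoint is conservative. Suppose it kills $(M',N)$. Completing gives $N=0$, hence $(M')^\wedge=0$, hence $b_*M'=0$. Thus $M'$ vanishes both along $b^{-1}(Z)$ and on its complement, and $M'=0$.
\end{proof}

\begin{lemma}\label{basechange}
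Let $S$ be noetherian and affine, and let $p\colon Y\to S$ be proper and flat. Then the natural map $p^*\Psi\to\Psi_Yp^*$ is invertible. In particular, $p^*$ takes the counit of $\Phi$ to the counit of $\Phi_Y$.
\end{lemma}

\begin{proof}
Let $T$ be $G$ or a test scheme. The category $\D(Y\times_ST)$ is generated under colimits by the objects $E\boxtimes M$, with $E$ perfect on $Y$ and $M\in\D(T)$. Since $p_*(E^\vee)$ is perfect and compatible with base change, $p^*\colon\D(T)\to\D(Y\times_ST)$ has a left adjoint $p_\#$ with
\[p_\#(E\boxtimes M)=(p_*E^\vee)^\vee\otimes M.\]
This formula shows that $p_\#$ commutes with pullback of test schemes. By \eqref{limit}, it defines a left adjoint to $p^*\colon\D(G^\vee)\to\D(G^\vee_Y)$. As $\Phi_Y(E\boxtimes M)=E\boxtimes\Phi M$, the same formula shows that $p_\#\Phi_Y\to\Phi p_\#$ is invertible. Now pass to right adjoints.
\end{proof}

\section{The counit along a section}\label{sec:origin}

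\begin{theorem}\label{section}
Let $G$ be a flat group over a noetherian scheme $S$. For all $\chi\in G^\vee(S)$ and $N\in\D(G^\vee)$, the counit induces an isomorphism $\chi^*\Phi\Psi N\to\chi^*N$.
\end{theorem}

The proof needs three lemmas. For these, assume that $S=\Spec k$ and fix an affine open cover $G=U_0\cup\dots\cup U_d$.

For a character $L$ over a $k$-algebra $B$, let $K(L)$ be its alternating \v Cech complex. It consists of flat $B$-modules in degrees $0,\dots,d$, commutes with base change, and represents the pullback of $\Phi(\cO_G)$ to $\Spec B$. For a $B$-module $M$, put
\[h(M)=\rH^0(G_B,L\otimes_BM)=\ker\bigl(K^0(L)\otimes_BM\to K^1(L)\otimes_BM\bigr).\]
The functor $h$ is left exact and commutes with filtered colimits. By flat base change, $h(h(M))=\rH^0(G_B^2,(L\boxtimes L)\otimes_BM)$. Pullback along $m$ and $e$ thus makes $h$ a comonad, with structure maps $\delta\colon h\to hh$ and $\epsilon\colon h\to\mathrm{id}$.

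A \emph{trivialization} of the character $L$ over a $B$-algebra $C$ is an element $\sigma\in h(C)$ with $\delta\sigma=\sigma\boxtimes\sigma$ and $\epsilon\sigma=1$. Such a section is nowhere zero, since $\sigma(g)\sigma(-g)=1$. So trivializations are the points of $\Spec B\times_{G^\vee}S$, where $S$ maps to $G^\vee$ by $\mathbf 1$.

The first lemma adapts Serre's local finiteness of comodules \cite[\S1.5]{Ser}. For affine groups, compare the ind-finiteness of the Cartier dual in \cite{AM}.

\begin{lemma}\label{finite}
Let $B$ be noetherian. The pairs $(C,\sigma)$, where $C$ is a finite $B$-algebra and $\sigma$ is a trivialization of $L$ over $C$, form a cofiltered category, and $\Spec B\times_{G^\vee}S=\colim\Spec C$. For every $B$-module $M$, the map
\[\colim_{(C,\sigma)}\Hom_B(C,M)\to h(M),\qquad\lambda\mapsto h(\lambda)(\sigma),\]
is bijective.
\end{lemma}

\begin{proof}
The functor of trivializations commutes with finite limits of algebras, because $h$ and $hh$ are left exact. Finite limits of finite $B$-algebras are finite. This gives cofilteredness.

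Let $\rho\colon V\to h(V)$ be an $h$-comodule and $V_1\subset V$ a submodule. Then $V_1^\circ=\rho^{-1}(h(V_1))$ is a subcomodule, being the kernel of the comodule map $V\to h(V/V_1)$. Applying $\epsilon$ shows that $V_1^\circ\subset V_1$. Since $h$ commutes with filtered colimits, every element of $V$ lies in a subcomodule that is finite over $B$.

Now let $\sigma$ be a trivialization over any $B$-algebra $C$, and suppose that $\sigma\in h(V_1)$ for a submodule $V_1\subset C$. We claim that $\sigma$ is defined over a finite subalgebra $C'$ contained in $V_1$. We may assume that $V_1$ is finite. Make $C$ a comodule by $c\mapsto c\sigma$. Then $V_1^\circ$ contains $1$, so the subalgebra
\[C'=\{c\in C: cV_1^\circ\subset V_1^\circ\}\]
is contained in $V_1^\circ$. If $v_1,\dots,v_r$ generate $V_1^\circ$, then $C'$ is the kernel of the map $(v_1,\dots,v_r)\colon C\to(C/V_1^\circ)^r$. As $v_i\sigma\in h(V_1^\circ)$, left exactness gives $\sigma\in h(C')$, proving the claim. Taking $V_1=C$ gives the description of the fibre product. Taking $V_1=\ker\lambda$ gives injectivity.

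For surjectivity, let $x\in h(M)$, and choose a finite subcomodule $V\subset h(M)$ containing $x$. Its coaction is an element
\[\sigma\in\Hom_B(V,h(V))=h(\End_BV)\]
with $\delta\sigma=\sigma\boxtimes\sigma$ and $\epsilon\sigma=1$. Since $\mu$ is commutative, the commutator of the two copies of $\sigma$ in $K^0(L)\otimes K^0(L)\otimes\End V$ vanishes. By Lazard's theorem, $K^0(L)$ is a filtered colimit of finite free modules $F$. For a suitable $F$, the element $\sigma$ lifts to $F\otimes\End V$ and the commutator already vanishes in $F\otimes F\otimes\End V$. The coordinates of this lift generate a commutative subalgebra $C\subset\End V$.

Then $\sigma$ lies in both $K^0(L)\otimes C$ and $h(\End V)$. Since $K^1(L)$ is flat, it lies in $h(C)$, and it is a trivialization. The linear map $\lambda\colon C\to M$ given by $\lambda(c)=\epsilon(cx)$ satisfies $h(\lambda)(\sigma)=h(\epsilon)(\delta x)=x$.
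\end{proof}

The second lemma says that higher cohomology can be killed by deforming the character.

\begin{lemma}\label{efface}
Let $L$ be a character over an artinian local $k$-algebra $\Lambda$ with algebraically closed residue field $\kappa$. Let $M$ be a finite $\Lambda$-module and $x\in\rH^i(G_\Lambda,L\otimes M)$, with $i>0$. There exist a surjection $\Lambda'\to\Lambda$ with nilpotent kernel, a lift $L'$ of the character $L$ to $\Lambda'$, and an injection of $\Lambda'$-modules $M\to M'$, such that $x$ maps to zero in $\rH^i(G_{\Lambda'},L'\otimes_{\Lambda'}M')$.
\end{lemma}

\begin{proof}
Choose $f\colon G_\Lambda\to A$ as in Lemma~\ref{artin}, and let $g$ be the relative dimension of $A$. Let $\Spec\Lambda_n$ be the $n$-th infinitesimal neighbourhood of the zero section in $A^\vee$. It is finite and free over $\Lambda$. With $\mathcal P$ the Poincar\'e character, put
\[L_n=L\otimes f^*\mathcal P|_{\Lambda_n},\qquad M_n=\Hom_\Lambda(\Lambda_n,M).\]
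Then $L_n$ lifts $L$, and $M=M_0\subset M_1\subset\cdots$. It suffices to show that
\[\colim_n\rH^i(G_{\Lambda_n},L_n\otimes_{\Lambda_n}M_n)=0\quad\text{for all }i>0.\]

The functors $M\mapsto M_n$ are exact, so we may assume that $M=\kappa$. Then $J=\colim M_n$ is the injective hull of the residue field at $0\in A_\kappa^\vee$. The group above is $\rH^i(A_\kappa^\vee,\widehat F\Lo J)$, where $\widehat F$ is the Fourier--Mukai transform of $F=f_*L_\kappa$. By Lemma~\ref{field}, we may replace $F$ by a line bundle in $\operatorname{Pic}^0(A_\kappa)$. Its transform is $\kappa(a)[-g]$ for a closed point $a$ \cite[\S13]{Mum}. Finally, $\kappa(a)\Lo J$ is $\kappa[g]$ if $a=0$ and is zero otherwise. So $\widehat F\Lo J$ is zero or a skyscraper sheaf in degree $0$.
\end{proof}

The third lemma provides a cover of $G^\vee$. A \emph{framing} of a character $L$ over a $k$-algebra $R$ consists, for each $a\in\{0,\dots,d\}$, of finitely supported sequences
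\[s_{a,i}\in\rH^0(U_{a,R},L),\quad t_{a,i}\in\rH^0(U_{a,R},L^{-1})\quad(i\in\mathbb N),\qquad\text{with }\sum_is_{a,i}t_{a,i}=1.\]
A framed character has no nontrivial automorphisms. Let $W^r(R)$ be the set of isomorphism classes of characters with $r+1$ framings. Thus $W^\bullet$ is the \v Cech nerve of $W^0\to G^\vee$.

\begin{lemma}\label{framing}
Every character over a ring admits a framing, and framings lift along surjections with nilpotent kernel. Each functor $W^r$ commutes with finite limits and filtered colimits of $k$-algebras.
\end{lemma}

\begin{proof}
Framings exist because $U_{a,R}$ is affine. To lift one, lift all the $s_{a,i}$ and $t_{a,i}$, and divide the $t_{a,i}$ by the unit $\sum_i s_{a,i}t_{a,i}$.

A line bundle on $U_{a,R}$ with such a pair of sequences is the same as a finitely supported matrix $(s_{a,i}t_{a,j})_{i,j}$ with trace one and vanishing $2\times2$ minors. Indeed, such a matrix is an idempotent of rank one. Sections of these line bundles, and maps between tensor products of their pullbacks, are again given by finitely supported matrices subject to polynomial identities. This applies to the other framings, to the gluing maps on $U_a\cap U_b$, and to $\mu$ and its inverse on the affine opens $(U_a\times U_b)\cap m^{-1}(U_c)$. The cocycle, associativity and commutativity conditions are also polynomial identities.

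Therefore $W^r$ is a finite limit of functors of the form $R\mapsto F\otimes_kR$. Here each $F$ is a direct sum of coordinate rings of affine opens in $G$, $G^2$ or $G^3$, so it is flat over $k$. Such functors commute with finite limits and filtered colimits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{section}]
\emph{Step 1: reductions.} The functor $\chi^*\Phi$ has the left adjoint $E\mapsto q^*E\otimes L_\chi^{-1}$. So we must show that the natural map
\[\RHom(\Phi(q^*E\otimes L_\chi^{-1}),N)\to\RHom(E,\chi^*N)\]
is invertible for all $E\in\D(S)$. By Zariski descent we may assume that $S=\Spec k$, and then that $E=\cO_S$. Translating by $\chi$ and using \eqref{formulas}, we may assume that $\chi=\mathbf 1$. The map becomes
\begin{equation}\label{goal}
\RHom(\Phi(\cO_G),N)\to\RG(S,\mathbf 1^*N),
\end{equation}
given by evaluation on the section $1\in\rH^0(G,\cO_G)$ of $\mathbf 1^*\Phi(\cO_G)$.

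For a prestack $X$ over $G^\vee$, put
\[\mathcal H(X)=\RHom_X(\Phi(\cO_G)|_X,N|_X),\qquad\mathcal E(X)=\RG(X\times_{G^\vee}S,N).\]
Evaluation gives a natural map $\alpha\colon\mathcal H\to\mathcal E$, whose value on $G^\vee$ is \eqref{goal}. Both functors take colimits of prestacks to limits. Since every character over a ring has a framing, $G^\vee$ is the geometric realization of $W^\bullet$. It is thus enough to show that $\alpha$ is invertible on $W=W^r$, for each $r$.

\medskip
\emph{Step 2: the fibre of $\alpha$.} By Lemma~\ref{framing}, the pairs $(B,w)$, with $B$ of finite type over $k$ and $w\in W(B)$, form a cofiltered category, and $W=\colim\Spec B$. Write $L_w$ for the character underlying $w$, and $N_w\in\D(B)$ for the pullback of $N$.

Applying Lazard's theorem one degree at a time, starting in degree $0$, shows that $K(L_w)$ is the filtered colimit of all the complexes $P\to K(L_w)$ of finite free modules in degrees $0,\dots,d$. Let $P^*$ denote the dual complex. Then
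\[\mathcal H(\Spec B)=\Rlim_PP^*\Lo_BN_w,\qquad\mathcal E(\Spec B)=\Rlim_{(C,\sigma)}C\Lo_BN_w,\]
the second equality by Lemma~\ref{finite}. We have $\colim_P\Hom_B(\rH^0(P^*),M)=h(M)$. By the same lemma, the sections $\sigma$ therefore identify the pro-modules $\{\rH^0(P^*)\}$ and $\{C\}$. This identification is functorial in $(B,w)$, and it turns $\alpha$ into the map induced by $P^*\to\rH^0(P^*)$. Hence the fibre of $\alpha$ on $W$ is
\begin{equation}\label{fibre}
\Rlim_{(B,w,P)}(\tau_{<0}P^*)\Lo_BN_w.
\end{equation}
Here a morphism $(B',w',P')\to(B,w,P)$ is a map $(B',w')\to(B,w)$ together with a map $P\to P'\otimes_{B'}B$ over $K(L_w)$. This index category is again cofiltered.

The complexes $\tau_{<0}P^*$ lie in degrees $-d,\dots,-1$. So \eqref{fibre} vanishes once we know that the system $\{\rH^{-i}(P^*)\}$ is pro-zero for each $i>0$.

\medskip
\emph{Step 3: pro-vanishing.} Fix $(B,w,P)$ and $i>0$, and put $Q=\rH^{-i}(P^*)$. Every class $x\in\rH^i(P\otimes_BM)$ induces a map $\bar x\colon Q\to M$. When $M$ is injective, all maps $Q\to M$ arise in this way.

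The finite module $Q$ embeds in a finite sum of injective hulls of residue fields of $B$. Each of these hulls is a filtered union of finite modules over rings $B_{\mathfrak p}/\mathfrak p^nB_{\mathfrak p}$. So there are finitely many triples $(\Lambda,M,x)$, with $\Lambda$ an artinian local $B$-algebra, $M$ a finite $\Lambda$-module and $x\in\rH^i(P\otimes_BM)$, such that the maps $\bar x$ are jointly injective. After a flat local extension of $\Lambda$ \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}, we may assume that its residue field is algebraically closed. By cofilteredness, it suffices to find for each triple a morphism $(B',w',P')\to(B,w,P)$ such that
\[\rH^{-i}(P'^*)\to Q\xrightarrow{\ \bar x\ }M\]
is zero.

Apply Lemma~\ref{efface} to the image of $x$ in $\rH^i(G_\Lambda,L_w\otimes M)$, obtaining $\Lambda'$, $L'$ and $M\subset M'$. By Lemma~\ref{framing}, the framings of $w_\Lambda$ lift to $L'$. The resulting point of $W(\Lambda')$ and the point $w$ together define a point of $W(B\times_\Lambda\Lambda')$. This comes from some $w'\in W(B')$ with $B'$ of finite type over $k$.

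Choose $P'\to K(L_{w'})$ so that $P\to K(L_w)$ factors through $P'\otimes_{B'}B$. The image of $x$ in $\rH^i(K(L_{w'})\otimes_{B'}M')$ is zero. After enlarging $P'$, its image in $\rH^i(P'\otimes_{B'}M')$ is zero too. So the composition $\rH^{-i}(P'^*)\to Q\to M\subset M'$ vanishes, as required.
\end{proof}

\section{Proper families of characters}\label{sec:families}

Let $Y$ be an $S$-scheme and $U\subset S$ an open subset. We call $\chi\in G^\vee(Y)$ \emph{exhaustive over $U$} if, for every geometric point $s$ of $U$, every object of $G^\vee(s)$ is isomorphic to $y^*\chi$ for some $y\in Y(s)$. This property is stable under base change on $S$.

\begin{theorem}\label{families}
Let $G$ be a flat group over a nonempty affine scheme $S$ of finite type over $\mathbb Z$. There exist a nonempty open $U\subset S$, a proper morphism $Y\to S$ that is flat over $U$, and a character $\chi\in G^\vee(Y)$ that is exhaustive over $U$.
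\end{theorem}

For an open subset $V$ of a noetherian scheme $Y$, a blow-up of $Y$ is \emph{$V$-admissible} if its centre is disjoint from $V$. We use two results of Raynaud and Gruson \cite[5.2.2 and 5.7.12]{RG}. A coherent sheaf on a $Y$-scheme of finite type that is flat over $V$ has flat strict transform after some $V$-admissible blow-up. A proper $Y$-scheme that is isomorphic to $Y$ over $V$ is dominated by such a blow-up.

The first lemma is a higher-dimensional form of Grothendieck's extension theorem over a discrete valuation ring \cite[Exp.~VIII, Thm.~7.1]{SGA7}.

\begin{lemma}\label{extend}
Let $H$ be a flat group that is smooth with connected fibres over a noetherian scheme $Y$, and let $V\subset Y$ be open. Every character of $H$ over $V$ extends to some $V$-admissible blow-up of $Y$.
\end{lemma}

\begin{proof}
After blowing up, $V$ is the complement of an effective Cartier divisor. It is then schematically dense, and stays so in further admissible blow-ups.

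Let $(L,\mu)$ be the character, and extend $L$ to a coherent sheaf on $H$. After blowing up, we may take this sheaf flat over $Y$. Since $H$ is smooth over $Y$, the sheaf is perfect, and its determinant is a line bundle $\overline L$ extending $L$. Twisting by a line bundle from $Y$, we arrange that the trivialization of $e^*L$ extends to one of $e^*\overline L$.

View $\mu$ as a trivialization over $V$ of the line bundle $\Theta=m^*\overline L^{-1}\otimes(\overline L\boxtimes\overline L)$ on $H^2$. It extends to a section $s$ of $\Theta(D)$, for some Cartier divisor $D$ on $Y$ supported outside $V$. The infinitesimal neighbourhoods of the zero section in $H^2$ are finite and locally free over $Y$. Let $\mathfrak c\subset\cO_Y$ be the ideal generated by the coordinates of the restrictions of $s$ to all of them. Its formation commutes with base change, and it is the unit ideal on $V$. After blowing it up, $\mathfrak c=\cO(-D')$ is invertible.

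By Krull's intersection theorem, the restriction of $s$ to $H^2_{D'}$ vanishes near the zero section. Every associated point of $H^2_{D'}$ is the generic point of a fibre, and so specializes to the zero section. Hence $s$ vanishes on $H^2_{D'}$.

Thus $s$ is a section of $\Theta(D-D')$, and by the definition of $\mathfrak c$ it is nonzero on every fibre. The fibres are integral, so the zero scheme of $s$ is flat over $Y$. It is empty over the dense open $V$, and therefore empty. Along the zero section, $s$ generates both $\Theta(D-D')$ and $\Theta$, so $D=D'$. We conclude that $\mu$ extends to an isomorphism. It is associative and commutative by schematic density.
\end{proof}

The next two lemmas compare an arbitrary flat group with a smooth one.

\begin{lemma}\label{torsion}
Let $\pi\colon H\to G$ be a finite surjective homomorphism of flat groups over a noetherian scheme $S$. Assume that $H$ is smooth, and that $\pi$ is invertible over $S[1/\ell]$ for some integer $\ell\geq1$. For every noetherian $S$-scheme $T$, the kernel and cokernel of $H(T)\to G(T)$ are torsion.
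\end{lemma}

\begin{proof}
The fibres of $F=\ker\pi$ have bounded order. So a nonzero multiple of any element of $F(T)$ vanishes on $T_\red$. For a square-zero ideal $J\subset\cO_T$, the elements vanishing modulo $J$ form the group $\Hom(\omega_F\otimes\cO_T,J)$, where $\omega_F=e^*\Omega_{F/S}$. This is killed by a power of $\ell$, since $\omega_F$ is. Hence $F(T)$ is torsion.

Let $g\in G(T)$. By noetherian induction, we may assume that a multiple of $g$ lifts to $H$ on every closed subscheme of $T$ other than $T$ itself. Let $\Lambda$ be the local ring of $T$ at a generic point, with residue field $\kappa$. If $\kappa$ has characteristic zero, then $g$ lifts over $\Lambda$. Suppose it has characteristic $p$. The fibre $\pi^{-1}(g_\kappa)$ is a torsor under the finite group $F_\kappa$, so a multiple of $g_\kappa$ lifts to $H(\kappa)$. This lift extends to $H(\Lambda)$ by smoothness. Since $\ker(G(\Lambda)\to G(\kappa))$ is killed by a power of $p$, a multiple of $g$ lifts over $\Lambda$.

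Replacing $g$ by a multiple, we obtain a lift over a nonempty open $V\subset T$. Let $\overline V$ be its schematic closure in the finite $T$-scheme $T\times_GH$. By the Artin--Rees lemma, there is a closed subscheme $T_1\subset T$ supported on $T\setminus V$ such that the finite map $T'=\overline V\sqcup T_1\to T$ is schematically dominant. This map is an isomorphism over $V$, and a multiple of $g$ lifts over $T'$.

Let $D\subset T$ be the subscheme defined by the conductor, and let $D'\subset T'$ be its preimage. Then $D\neq T$, so a multiple of $g$ lifts over $D$. Since $F(D')$ is torsion, suitable multiples of the lifts over $T'$ and $D$ agree on $D'$. They glue, because $T$ is the pushout of $T'$ and $D$ along $D'$ \cite[\S\S4--5]{Fer}.
\end{proof}

We use the reduced fibre theorem of Bosch, L\"utkebohmert and Raynaud \cite{BLR} in the following form \cite[Thm.~3.5.5]{Tem}. Let $X\to S$ be a dominant morphism of finite type between integral noetherian schemes, with geometrically reduced generic fibre. After an alteration $S_1\to S$, there is a finite morphism $\widetilde X\to X_{S_1}$, invertible on the generic fibre, such that $\widetilde X\to S_1$ is flat with geometrically reduced fibres.

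\begin{lemma}\label{smoothen}
Let $G$ be a flat group over an integral scheme $S$ of finite type over $\mathbb Z$. There exist an alteration $S_1\to S$, a smooth flat group $H$ over $S_1$ with connected fibres, and homomorphisms
\[G_{S_1}\xrightarrow{\ u\ }H\xrightarrow{\ v\ }G_{S_1}\]
with $vu=[n]$ for some $n\geq1$.
\end{lemma}

\begin{proof}
We replace $S$ by alterations freely. We may then assume that the reduced identity component of the generic fibre is a smooth subgroup, and that its schematic closure $G'\subset G$ is flat. So $G'$ is a subgroup. Some $[n_1]$ maps $G$ into $G'$ on the generic fibre, and hence everywhere by flatness.

Apply the reduced fibre theorem to $G'$, obtaining $\pi\colon\widetilde G\to G'$, and normalize $S$. Each fibre power $\widetilde G^r$ is flat over $S$, with reduced fibres and smooth generic fibre. It is therefore normal by Serre's criterion. Since $\pi$ is finite, the group operations of the generic fibre extend to $\widetilde G$. Thus $\widetilde G$ is a flat group with geometrically reduced fibres, so it is smooth.

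The scheme $G'_{\mathbb Q}$ is smooth over $S_{\mathbb Q}$, hence normal. So $\pi$ becomes invertible after inverting an integer. Applying Lemma~\ref{torsion} to $\mathrm{id}\in G'(G')$ gives $u_0\colon G'\to\widetilde G$ with $\pi u_0=[n_2]$ for some $n_2\geq1$. It is a homomorphism because it is one on the generic fibre.

Let $H$ be the identity component of $\widetilde G$, an open subgroup \cite[Exp.~VI$_\mathrm B$, 3.10]{SGA3}. The component groups of the fibres have bounded order, so some $[n_3]$ maps $\widetilde G$ into $H$. Take $u=[n_3]u_0[n_1]$, and let $v$ be induced by $\pi$.
\end{proof}

\begin{lemma}\label{nilpotent}
Let $G$ be a flat group over a noetherian scheme $Y$, let $V\subset Y$ be open, and let $\chi\in G^\vee(V)$. Suppose that $\chi|_{V_\red}$ extends to a proper $Y_\red$-scheme that is isomorphic to $Y_\red$ over $V_\red$. Then $\chi$ extends to a proper $Y$-scheme that is isomorphic to $Y$ over $V$.
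\end{lemma}

\begin{proof}
The character $\chi|_{V_\red}$ extends to a blow-up of $Y_\red$ whose centre has support $Y\setminus V$. Blow up $Y$ in the same centre. We may then assume that $j\colon V\to Y$ is the complement of an effective Cartier divisor, and that $\chi|_{V_\red}$ extends to $Y_\red$.

Let $\mathcal N$ be the nilradical of $\cO_V$, and put
\[\mathcal R=\cO_Y+j_*\mathcal N=\cO_{Y_\red}\times_{j_*\cO_{V_\red}}j_*\cO_V.\]
The map $j_*\cO_V\to j_*\cO_{V_\red}$ is onto because $j$ is affine. The fibre product is preserved by the flat base changes to $G$, $G^2$ and $G^3$. By Milnor patching of line bundles \cite[Thm.~2.2]{Fer}, the characters over $V$ and $Y_\red$ glue to one over $\Spec_Y\mathcal R$. Now $\mathcal R$ is a filtered union of finite $\cO_Y$-subalgebras, all equal to $\cO_V$ on $V$. The character descends to one of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{families}]
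Let $\eta$ be a generic point of $S$. Apply Lemma~\ref{smoothen} to its reduced closure, obtaining $S_1$, $H$, $u$, $v$ and $n$.

By the construction in \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}, some filtered union of finite free local $\cO_{S,\eta}$-algebras is artinian with algebraically closed residue field. Apply Lemma~\ref{artin} over this ring and spread out. We obtain an open neighbourhood $U$ of $\eta$, a finite locally free surjection $U_1\to U$, an $S$-morphism $(U_1)_\red\to S_1$, and an affine, faithfully flat homomorphism $f\colon G_{U_1}\to A$ to an abelian scheme.

Let $V=A^\vee$, which is proper and flat over $U$. Let $\chi_0\in G^\vee(V)$ be the pullback by $f$ of the Poincar\'e character. It is exhaustive over $U$ by Lemma~\ref{field}. So is $\chi_0^{\otimes n}$, since $[n]$ is surjective on $A^\vee$.

By Nagata's theorem, $V$ is a dense open subscheme of a proper $S$-scheme $Y$. As $V$ is proper over $U$, we have $Y_U=V$. Let $Y_0\subset Y_\red\times_SS_1$ be the closure of the graph of $V_\red\to S_1$. By Lemma~\ref{extend}, the character $v^*(\chi_0|_{V_\red})$ of $H$ extends to a $V_\red$-admissible blow-up of $Y_0$. Pulling back by $u$ gives an extension of $\chi_0^{\otimes n}|_{V_\red}$. By Lemma~\ref{nilpotent}, $\chi_0^{\otimes n}$ then extends to a proper $Y$-scheme that is isomorphic to $Y$ over $V$. This is the required family.
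\end{proof}

\section{The Fourier equivalence}\label{sec:main}

\begin{theorem}\label{main}
For every flat group $G$ over a locally noetherian scheme $S$, the functor $\Phi\colon\D(G)\to\D(G^\vee)$ is an equivalence.
\end{theorem}

The compatibility with convolution in Theorem~\ref{A} was noted in \eqref{formulas}. We first isolate the inductive step.

\begin{proposition}\label{step}
Let $S$ be noetherian and affine, and let $Z\subset S$ be a closed subscheme. Assume that:
\begin{enumerate}
\item $\Phi_{Z_n}$ is an equivalence for every infinitesimal neighbourhood $Z_n$ of $Z$;
\item there is a proper flat $p\colon Y\to S$ with a character $\chi$ that is exhaustive over $S\setminus Z$.
\end{enumerate}
Then $\Phi$ is an equivalence.
\end{proposition}

\begin{proof}
By Corollary~\ref{conservative}, it suffices to prove that the counit is invertible. Let $N\in\D(G^\vee)$, and let $N'$ be the cone of $\Phi\Psi N\to N$.

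By Lemma~\ref{basechange}, $p^*N'$ is the cone of the counit for $\Phi_Y$. By Theorem~\ref{section} over the base $Y$, we get $\chi^*N'=0$. Since $\chi$ is exhaustive, $N'$ vanishes at all geometric points of $G^\vee$ over $S\setminus Z$.

By \eqref{limit}, \eqref{completion} and the first assumption, $\Phi$ restricts to an equivalence $\D_Z(G)\to\D_Z(G^\vee)$ between the objects that vanish away from $Z$. Let $E$ be the Koszul complex on generators of the ideal of $Z$. Both $\Phi$ and $\Psi$ commute with tensoring by the perfect complex $E$. In particular, $\Psi(N\otimes E)$ lies in $\D_Z(G)$. It is therefore the image of $N\otimes E$ under the right adjoint of the restricted functor, which is its inverse. Hence $N'\otimes E=0$, and $N'$ also vanishes at all geometric points over $Z$. Thus $N'=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The statement is Zariski local on the base. A flat group over a ring descends to a flat group over a finitely generated subring \cite[IV, 8.10.5 and 11.2.6]{EGA}. So it suffices to prove the following claim.

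\emph{If $S$ is affine and of finite type over $\mathbb Z$, then $\Phi_T$ is an equivalence for every noetherian $S$-scheme $T$.}

By noetherian induction, we may assume this for all closed subschemes of $S$ other than $S$. Choose $U$, $Y$ and $\chi$ as in Theorem~\ref{families}, and let $Z=S\setminus U$. The induction hypothesis applies to every noetherian scheme over an infinitesimal neighbourhood of $Z$.

Choose a $U$-admissible blow-up $S'\to S$ such that the strict transform $Y'$ of $Y$ is flat over $S'$. Then $Y'$ is proper over $S'$ and agrees with $Y$ over $U$, so $\chi|_{Y'}$ is exhaustive over $U$.

Let $T$ be a noetherian $S$-scheme, and put $T'=T\times_SS'$. Proposition~\ref{step} applies to every affine open of $T'$, so $\Phi_{T'}$ is an equivalence. Denote completions along the preimages of $Z$ by hats. Apply Lemma~\ref{blowup} to the base changes of $T'\to T$ to $G$ and to all test schemes. Using \eqref{limit}, we obtain
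\[\D(G_T)=\D(G_{T'})\times_{\D(G_{\widehat T'})}\D(G_{\widehat T}),\qquad
\D(G^\vee_T)=\D(G^\vee_{T'})\times_{\D(G^\vee_{\widehat T'})}\D(G^\vee_{\widehat T}).\]
The Fourier transform respects these decompositions. It is an equivalence over $T'$, and by induction it is one over $\widehat T$ and $\widehat T'$. Hence $\Phi_T$ is an equivalence.
\end{proof}

As a first consequence, the familiar formula for the coherent cohomology of a dual abelian scheme holds for all degenerations.

\begin{corollary}\label{functions}
Let $S=\Spec k$ be noetherian. Then $\D(G^\vee)$ is compactly generated, and $\rH^0(G^\vee,\cO)=k$. If $G$ is smooth, then $\rH^i(G^\vee,\cO)\simeq\bigwedge^i\Lie(G)$ for all $i\geq0$.
\end{corollary}

\begin{proof}
The category $\D(G)$ is compactly generated. Since $\Phi(e_*\cO_S)=\cO_{G^\vee}$, we have $\rH^i(G^\vee,\cO)=\operatorname{Ext}^i_G(e_*\cO_S,e_*\cO_S)$. This is $k$ for $i=0$. For smooth $G$, the zero section is a regular immersion with normal bundle $\Lie(G)$, and the Koszul resolution gives the formula.
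\end{proof}

\section{Biduality}\label{sec:bidual}

We recover points of $G$ from its derived category, in the spirit of Tannaka duality \cite{Bha16}.

\begin{theorem}\label{bidual}
Let $G$ be a flat group over a locally noetherian scheme $S$. For every locally noetherian $S$-scheme $T$, the evaluation map $G(T)\to G^{\vee\vee}(T)$ is an equivalence.
\end{theorem}

\begin{proof}
We may assume that $T=S=\Spec k$. An object of $G^{\vee\vee}(S)$ is a line bundle $\mathcal L$ on $G^\vee$ with an associative and commutative isomorphism $m^*\mathcal L\simeq\mathcal L\boxtimes\mathcal L$.

By Corollary~\ref{functions}, applied to $G$ and $G^2$, all functions on $G^\vee$ and on $G^\vee\times G^\vee$ come from $k$. An automorphism $c\in k^\times$ of $\mathcal L$ rescales the multiplicative structure by $c$. So any two multiplicative structures on $\mathcal L$ are related by a unique automorphism. Therefore $G^{\vee\vee}(S)$ is discrete and injects into $\operatorname{Pic}(G^\vee)$.

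The line bundle attached to $g\in G(S)$ is $\Phi(g_*\cO_S)$. Since $g_*\cO_S$ determines $g$, Theorem~\ref{main} shows that evaluation is injective. It remains to prove surjectivity, which we may do locally on $S$.

Given $\mathcal L$, write $\mathcal L=\Phi(M)$. Let $\Delta\colon G\to G^2$ be the diagonal, whose dual is the group law of $G^\vee$. By \eqref{formulas} and Theorem~\ref{main} for $G^2$, multiplicativity gives
\[\Delta_*M\simeq M\boxtimes M,\qquad q_*M=\mathbf 1^*\mathcal L\simeq\cO_S.\]

Let $s\colon\Spec\kappa\to S$ be a geometric point. If $M_s$ has nonzero fibres at $x$ and $y$, then every point of $G_s\times G_s$ over $(x,y)$ lies on the diagonal. This forces $x=y$ to be a closed point. Since $\RG(G_s,M_s)=\kappa$, we conclude that $M_s\simeq\kappa(g_s)$ for a unique $g_s\in G(\kappa)$.

Let $V\subset G$ be an affine open. We claim that the set of $s$ with $g_s\in V$ is open in $S$. Choose a perfect complex $Q$ on $G$ with support $-(G\setminus V)$ \cite[Lem.~3.4]{Tho}. The functor $M*(-)$ corresponds under $\Phi$ to $\mathcal L\otimes(-)$. It is thus an equivalence and preserves compact objects, so $M*Q$ is perfect. Its restriction to $G_s$ is the translate of $Q_s$ by $g_s$. Hence the support of the perfect complex $e^*(M*Q)$ is the set of $s$ with $g_s\notin V$. This proves the claim.

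After shrinking $S$, we may therefore assume that all $g_s$ lie in one affine open $j\colon V\to G$. Then $M\to j_*j^*M$ is an isomorphism, as it is one over every geometric point of $S$. So $\RG(V,M)=\RG(G,M)\simeq k$. The $\cO(V)$-module structure on $k$ is a $k$-algebra map $\cO(V)\to k$, that is, a section $g\in V(S)$. We obtain $M\simeq g_*\cO_S$, and $\mathcal L$ is the image of $g$.
\end{proof}

\begin{corollary}\label{ff}
For flat groups $G$ and $H$ over a locally noetherian scheme, the map $\Hom(G,H)\to\Hom(H^\vee,G^\vee)$ is an equivalence.
\end{corollary}

\begin{proof}
We have $\Hom(H^\vee,G^\vee)\simeq\Hom(G,H^{\vee\vee})$. The latter depends only on the values of $H^{\vee\vee}$ on $G$, $G^2$ and $G^3$, which are locally noetherian. Now apply Theorem~\ref{bidual} to $H$.
\end{proof}

\section{The de Rham transform}\label{sec:dR}

Let $S$ be a locally noetherian $\mathbb Q$-scheme. A flat group $G$ over $S$ is smooth. Let $\mathfrak g$ be its Lie algebra, so that the invariant differential operators form the algebra $\Sym\mathfrak g$.

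A character of $G_{\dR}=G/\widehat G$ is a character $L$ of $G$ together with a trivialization on the formal group $\widehat G$. In characteristic zero, such a trivialization is a splitting of the extension of $\mathfrak g$ by $\Lie(\Gm)$ defined by $L$. Equivalently, it is a multiplicative connection $\nabla$ on $L$, which is automatically integrable. Thus the forgetful map
\[\pi\colon G^\vee_{\dR}\to G^\vee\]
is a torsor under the vector group $\Spec\Sym\mathfrak g$.

For $M\in\D(\mathcal D_{G/S})$, define $\Phi_{\dR}(M)\in\D(G_{\dR}^\vee)$ by its value on a character $(L,\nabla)$ over an affine scheme $T$:
\[\Phi_{\dR}(M)|_{(L,\nabla)}=\RG(G_T,M_T\otimes L)\Lo_{\Sym\mathfrak g_T}\cO(T).\]
By the Koszul resolution, this is the de Rham cohomology of $M_T\otimes L$, up to a shift and a twist by $\det\mathfrak g$.

\begin{theorem}\label{derham}
The functor $\Phi_{\dR}\colon\D(\mathcal D_{G/S})\to\D(G_{\dR}^\vee)$ is an equivalence.
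\end{theorem}

\begin{proof}
Let $\mathrm{ind}=\mathcal D_{G/S}\otimes_{\cO_G}(-)$, with right adjoint the forgetful functor $\mathrm{obl}$. For $F\in\D(G)$, we have $\mathrm{ind}(F)\otimes L\simeq\mathrm{ind}(F\otimes L)$. As a $\Sym\mathfrak g$-module, this is $\Sym\mathfrak g\otimes(F\otimes L)$. Hence $\Phi_{\dR}\circ\mathrm{ind}\simeq\pi^*\Phi$.

We claim that the resulting map $\Phi\circ\mathrm{obl}\to\pi_*\Phi_{\dR}$ is invertible. Let $L$ be a character of $G$ over an affine scheme $T$. Choose a multiplicative connection $\nabla_0$ on $L$, which identifies the fibre of $\pi$ with $\Spec\Sym\mathfrak g_T$. Put $R=\RG(G_T,M_T\otimes L)$. The value of $\pi_*\Phi_{\dR}M$ at $L$ is the complex of derived coinvariants of $R\otimes\Sym\mathfrak g_T$, where $x\in\mathfrak g_T$ acts by $\nabla_0(x)\otimes1+1\otimes x$. The map $r\mapsto r\otimes1$ identifies $R$ with this complex, proving the claim.

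By Theorem~\ref{main}, it follows that
\[\RHom(\mathrm{ind}F,M)\simeq\RHom(\Phi F,\pi_*\Phi_{\dR}M)\simeq\RHom(\Phi_{\dR}\,\mathrm{ind}F,\Phi_{\dR}M).\]
The objects $\mathrm{ind}F$ generate the source under colimits, and $\Phi_{\dR}$ preserves colimits. So $\Phi_{\dR}$ is fully faithful. Its image contains $\pi^*N$ for all $N\in\D(G^\vee)$, again by Theorem~\ref{main}. These objects generate $\D(G^\vee_{\dR})$ because $\pi$ is affine.
\end{proof}

\end{document}
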